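\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\K}{\mathbb K}
\newcommand{\angs}[1]{\langle #1\rangle}
\newcommand{\git}{/\!\!/}

\begin{document}

\title{Open orbits on multiple flag varieties and anticanonical stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a semisimple group $G$ of any type and arbitrary parabolic subgroups
$P_{(1)},\ldots,P_{(n)}$, we compute the codimension of a general $G$-orbit on
$G/P_{(1)}\times\ldots\times G/P_{(n)}$ from the root system and Schubert calculus. This gives a
necessary and sufficient condition for an open orbit. The same is done for any connected
reductive group acting on a flag variety or on a vector space, which extends the Kac--Schofield
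theory of general quiver representations. The proof rests on a stability theorem: when a
reductive group acts on a Fano variety with log terminal singularities, general points are
polystable for the anticanonical bundle if and only if their stabilizers are reductive.
\end{abstract}

\maketitle

\section*{Introduction}

We work over an algebraically closed field $\K$ of characteristic zero. Take a connected
semisimple group $G$ and parabolic subgroups $P_{(1)},\ldots,P_{(n)}$, and let $G$ act diagonally
on the \textit{multiple flag variety}
$$
X=G/P_{(1)}\times\ldots\times G/P_{(n)}.
$$
For $n\le2$ the Bruhat decomposition provides an open orbit. For larger $n$ two questions arise.
When does $X$ contain an open $G$-orbit? If it does not, what is the codimension $c(G,X)$ of a
general orbit?

The first question was answered by Popov \cite{Po1} when the $P_{(i)}$ are equal and maximal, and
by Devyatov \cite{Dev} when they are equal and $G$ has no factors of type $A$. The general problem
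and its relation to tensor product multiplicities are discussed in \cite{Po2} and in the survey
\cite{Sm}. Triples containing a Borel subgroup are treated in \cite{Litt}, \cite{Pan}, \cite{Stem}.

For $G=SL_l$, tuples of flags are representations of a star-shaped quiver, and both questions are
answered by the theory of Kac \cite{Kac} and Schofield \cite{Sch}; see \cite{Po2}, and also
\cite{CHZ}. That theory has two parts. First, a general representation splits into summands whose
endomorphisms are scalars. Second, the dimension vectors of such summands are recognized as follows.

\begin{theorem}\label{schofield}
\cite[Theorem 6.1]{Sch} Let $\angs{\cdot,\cdot}$ be the Euler form of a quiver. A general
representation of dimension $\alpha$ has only scalar endomorphisms if and only if
$\angs{\beta,\alpha}>\angs{\alpha,\beta}$ for the dimension $\beta$ of each of its non-zero proper
subrepresentations.
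\end{theorem}

We extend both parts to all reductive groups. Kac's splitting comes from a maximal torus of the
stabilizer, and outside type $A$ this torus is not enough. For instance, the stabilizer in $Sp_4$
of three general points of $\mathbf P^3$ has a one-dimensional unipotent identity component.

The following definitions make sense for any connected reductive $G$. Fix a maximal torus $T$.
For a one-parameter subgroup $\tau$ of $T$, let $G^\tau$ be its centralizer, and let $P(\tau)$ be
the parabolic subgroup whose roots satisfy $\angs{\alpha,\tau}\ge0$. For a parabolic subgroup
$Q\supseteq T$, let $\rho(Q)$ be the half-sum of the roots of its unipotent radical. A
\textit{Schubert problem} on $X$ is a tuple $(\tau;Q_1,\ldots,Q_n)$, where $Q_i\supseteq T$ is
conjugate to $P_{(i)}$. We call it
\begin{itemize}
\item \textit{feasible} if the classes of the $n$ Schubert varieties
$\overline{Q_iP(\tau)/P(\tau)}$ have non-zero product in the Chow ring of $G/P(\tau)$;
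\item \textit{contracting} if it is feasible and $\angs{\rho(Q),\tau}\ge0$ for every maximal
parabolic subgroup $Q$ containing one of the $Q_i$;
\item \textit{balanced} if it is feasible and $\sum_i\angs{\rho(Q_i),\tau}=0$.
\end{itemize}
A problem with trivial $\tau$ has all three properties.

Given a contracting problem, put $L=G^\tau$. Let $Q_i'$ be the intersection of the maximal
parabolic subgroups $Q\supseteq Q_i$ with $\angs{\rho(Q),\tau}=0$, or $G$ if there are none. Writing
$Z(L)$ for the center of $L$, put
$$
Y=\prod_{i=1}^nL/(L\cap Q_i'),\qquad S=Z(L)\cap\bigcap_{i=1}^n[Q_i',Q_i'].
$$
Thus $Y$ is a multiple flag variety of $L$.

\begin{theorem}\label{main}
Let $X$ be a multiple flag variety of a semisimple group $G$. Choose a contracting problem on $X$
with $\dim S$ as large as possible. On the resulting variety $Y$, choose a balanced problem
$(\sigma;R_1,\ldots,R_n)$ for which the center of $M=L^\sigma$ has the largest possible dimension.
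Then
$$
c(G,X)=\sum_{i=1}^n\dim M/(M\cap R_i)-\dim[M,M].
$$
In particular, $G$ has an open orbit on $X$ if and only if the right-hand side is zero.
\end{theorem}

Each choice is made from a finite list, because only the signs of finitely many linear forms on
$\tau$ and $\sigma$ matter. So Theorem \ref{main} is a finite procedure on the root system, as is
the known answer in type $A$. We do not tabulate its output or estimate its running time. In
Section \ref{open} we prove it for any connected reductive group acting on a flag variety
(Theorem \ref{general}). As a special case, we obtain a criterion, in terms of weights, for an
arbitrary representation to be prehomogeneous (Corollary \ref{linear}).

We now turn to the extension of Theorem \ref{schofield}, on which Theorem \ref{main} depends. It
holds far beyond flag varieties. By a \textit{Fano variety} we mean a normal projective variety
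whose anticanonical divisor is $\mathbb Q$-Cartier and ample.

\begin{theorem}\label{stability}
Let a connected reductive group $G$ act on an irreducible variety $X$ with log terminal
singularities. Let $mK_X$ be Cartier, $m>0$, and give $\mathcal O(mK_X)$ its natural $G$-action.
\begin{enumerate}
\item If general points of $X$ have reductive stabilizers, then every non-zero vector over a
general point has a closed orbit in the total space of $\mathcal O(mK_X)$.
\item The converse holds if $X$ is Fano or affine.
\end{enumerate}
Thus, for $X$ Fano, general points are anticanonically polystable if and only if their stabilizers
are reductive, and anticanonically stable if and only if their stabilizers are finite.
\end{theorem}

For a semisimple group acting on a vector space, this is Popov's stability criterion \cite{Po0}.
For a space of quiver representations, it yields Theorem \ref{schofield} through the
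Hilbert--Mumford criterion. For multiple flag varieties it takes the following form.

\begin{corollary}\label{finite}
A semisimple group $G$ acts on a multiple flag variety $X$ with finite general stabilizers if and
only if
$$
\angs{\rho(Q_1)+\ldots+\rho(Q_n),\tau}<0
$$
for every feasible problem $(\tau;Q_1,\ldots,Q_n)$ with non-trivial $\tau$. When $\dim X=\dim G$,
these inequalities are equivalent to the existence of an open orbit.
\end{corollary}

Several ingredients come from earlier work. The passage from one-parameter subgroups to Schubert
calculus is the one used for eigenvalue problems in \cite{BS}, \cite{Res}, and for quivers in
\cite{CB}. Restriction to fixed points follows Luna \cite{Lu2} and Luna--Richardson \cite{LR}.
Producing anticanonical sections from wedges of vector fields is classical, and Luna \cite{Lu1}
used invariant quadratic forms to prove that general orbits are closed. We prove Theorem
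\ref{stability} by combining these last two devices with adjunction on the family of orbit closures.

\section{Preliminaries}

From now on $G$ is connected and reductive, $G'=[G,G]$, and $\mathfrak g$ is the Lie algebra of
$G$. Reductive stabilizers may be disconnected. A property holds at \textit{general} points if it
holds on a dense open set. All limits are taken as $t\to0$.

By Rosenlicht's theorem, an irreducible $G$-variety $X$ has a dense invariant open subset with a
geometric quotient. Hence the codimension $c(G,X)$ of a general orbit is the transcendence degree
of $\K(X)^G$.

Let $V$ be an irreducible affine $G$-variety. A point of $V$ is \textit{stable} if its orbit is
closed and its stabilizer is finite. We use the following standard facts, see \cite{PV}.
\begin{enumerate}
\item[(F1)] A point whose orbit is affine has a reductive stabilizer (Matsushima).
\item[(F2)] A point $v$ is stable if and only if $\lim\tau(t)v$ exists for no non-trivial
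one-parameter subgroup $\tau$ (Hilbert--Mumford).
\item[(F3)] The stable points form an open set. We have $\K(V\git G)=\K(V)^G$ if this set is
non-empty, and also if $G$ is semisimple and $\K[V]$ is factorial.
\end{enumerate}

Let $\mathcal A$ be an ample linearized line bundle on a projective $G$-variety. A point is
\textit{polystable} if a non-zero vector of $\mathcal A^{-1}$ over it has a closed orbit in the
affine cone. It is \textit{stable} if its stabilizer is moreover finite. The total space of
$\mathcal A^{-1}$ maps properly onto the cone, and isomorphically away from the zero section. So
closedness may be tested in the total space.

\begin{proposition}\label{luna}
\cite{Lu2} For an affine $G$-variety $V$ and a one-parameter subgroup $\tau$, the natural morphism
$V^\tau\git G^\tau\to V\git G$ is finite.
\end{proposition}

Luna states this with the normalizer of $\tau(\K^*)$, in which $G^\tau$ has finite index.

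Let $X$ be a flag variety of a connected reductive group $H$, and let $G$ act through a
homomorphism $G\to H$. A \textit{pair} $(\tau,C)$ consists of a one-parameter subgroup $\tau$ of
$G$ and a component $C$ of the fixed locus $X^\tau$. Put
$$
C^+=\{x\in X:\lim\tau(t)x\in C\}.
$$
Then $C$ is a flag variety of $H^\tau$, and $C^+$ is an orbit of the parabolic subgroup of $H$
defined by $\tau$. Following \cite{Res}, we call the pair \textit{dominant} if $GC^+$ is dense in
$X$. In this case $C^+$ meets every dense invariant open subset of $X$.

\begin{lemma}\label{generic}
There is a dense invariant open set $X^{\rm gen}\subseteq X$ such that every pair $(\tau,C)$ with
$C^+\cap X^{\rm gen}\ne\varnothing$ is dominant.
\end{lemma}

\begin{proof}
Up to conjugation, $\tau$ lies in $T$. Such $\tau$ define finitely many parabolic subgroups of $H$,
each with finitely many orbits on $X$. So there are finitely many sets $GC^+$. Remove the closures
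of those that are not dense.
\end{proof}

For a multiple flag variety we take $H=G^n$. A Schubert problem $(\tau;Q_1,\ldots,Q_n)$ then gives
the pair with $C=\prod G^\tau/(G^\tau\cap Q_i)$, and every pair is conjugate to one of these.

\begin{lemma}\label{schubert}
{\rm(1)} A Schubert problem is feasible if and only if its pair is dominant.

{\rm(2)} Let $U$ be a $G$-module and $\tau$ a one-parameter subgroup of $T$. Let $U_{\ge0}$ be the
sum of the weight spaces $U_\chi$ with $\angs{\chi,\tau}\ge0$. Then $GU_{\ge0}$ is dense in $U$ if
and only if the product of the remaining weights, taken with multiplicities, lies outside the
ideal generated by the homogeneous Weyl group invariants of positive degree.
\end{lemma}

\begin{proof}
(1) Identify $X$ with $\prod G/Q_i$. A point $(g_iQ_i)_i$ lies in $gC^+$ exactly when $gP(\tau)$
lies in all the sets $g_iQ_iP(\tau)/P(\tau)$. By Kleiman's theorem \cite{Kl}, for general $g_i$ the
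closures of these sets intersect properly, and the intersection of the sets is dense in that of
the closures. So this intersection is non-empty exactly when the product of the classes is non-zero.

(2) Take a Borel subgroup $B$ with $T\subseteq B\subseteq P(\tau)$. Each $u\in U$ defines a section
of the bundle $G\times_B(U/U_{\ge0})$ on $G/B$, and this section has a zero exactly when
$u\in GU_{\ge0}$. These sections generate the bundle. Hence a general one has a zero exactly when
the top Chern class is non-zero. In Borel's presentation of the rational Chow ring of $G/B$, that
class is the stated product up to sign.
\end{proof}

\section{Closed orbits in the canonical bundle}

We first treat a single orbit closure.

\begin{lemma}\label{delta}
Let $F$ be a smooth irreducible $G$-variety with an open orbit $O$ whose stabilizers are reductive.
Then $\mathcal O(-2K_F)$ has an invariant section $\delta$ whose zero set is $F\setminus O$ and
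whose order along each component of this set is at least $2$.
\end{lemma}

\begin{proof}
The trace form of a faithful $G$-module is non-degenerate on the Lie algebra of every reductive
subgroup of $G$. Take an orthonormal basis $\xi_1,\ldots,\xi_N$ of $\mathfrak g$, regard its
elements as vector fields on $F$, and put
$$
\delta=\sum_{i_1<\ldots<i_d}(\xi_{i_1}\wedge\ldots\wedge\xi_{i_d})^2,\qquad d=\dim F.
$$
This section is the image of the element of $S^2\Lambda^d\mathfrak g$ dual to the induced form on
$\Lambda^d\mathfrak g$. So it is invariant and does not depend on the orthonormal basis.

For $x\in O$, choose the basis adapted to $\mathfrak g=\mathfrak g_x\oplus\mathfrak g_x^\perp$.
Then exactly one summand is non-zero at $x$, so $\delta(x)\ne0$. Orbits outside $O$ have dimension
less than $d$, so every wedge vanishes on $F\setminus O$. Hence $F\setminus O$ is the zero set of
$\delta$, and its components are divisors. Each summand, being a square, has order at least $2$
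along them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stability}]
(1) Choose a smooth dense invariant open set $X^\circ$ on which all stabilizers are reductive and
which has a geometric quotient $\pi\colon X^\circ\to B$, with $B$ smooth and affine. Let
$\overline B$ be a projective closure of $B$. Let $\widetilde X$ be an equivariant resolution of
the closure of the graph of $\pi$ in $X\times\overline B$ that is an isomorphism over the smooth
locus \cite{Ko}. We obtain a proper birational equivariant morphism $f\colon\widetilde X\to X$,
which is an isomorphism over $X^\circ$, and an invariant morphism
$q\colon\widetilde X\to\overline B$ extending $\pi$. Since $X$ is log terminal,
$$
mK_{\widetilde X}=f^*(mK_X)+\sum_jma_jE_j,\qquad a_j>-1,
$$
where the $E_j$ are distinct prime divisors disjoint from $X^\circ$.

For general $b\in B$, the fiber $F=q^{-1}(b)$ has three properties.
\begin{enumerate}
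\item[(a)] The morphism $q$ is smooth along $F$, by generic smoothness. In particular, $F$ has pure
dimension $d=\dim X-\dim B$.
\item[(b)] The orbit $O=\pi^{-1}(b)$ is dense in $F$. Indeed, $\widetilde X\setminus X^\circ$ has
dimension less than $\dim X$, so its general fiber over $\overline B$ has dimension less than $d$.
\item[(c)] The divisor $\sum_jE_j|_F$ is reduced, since it is a general fiber of a morphism from
the reduced scheme $\bigcup_jE_j$ and the characteristic is zero.
\end{enumerate}

Put $\mathcal M=f^*\mathcal O(mK_X)|_F$. The normal bundle of $F$ is $F\times T_bB$, and $G$ acts
trivially on $T_bB$. So adjunction gives an equivariant isomorphism
$$
\mathcal M^{-2}\cong\mathcal O\Bigl(-2mK_F+2\sum_jma_jE_j|_F\Bigr).
$$
Take $\delta$ from Lemma \ref{delta}. Then $\delta^m$ defines an invariant rational section $s$ of
$\mathcal M^{-2}$ with
$$
\mathop{\rm div}s=m\mathop{\rm div}\delta+2m\sum_ja_jE_j|_F.
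$$
This divisor is supported on $F\setminus O$. By (c), each component of $F\setminus O$ occurs in at
most one $E_j|_F$, and with multiplicity one. Its coefficient in $\mathop{\rm div}s$ is therefore
at least $2m(1+a_j)>0$ if it occurs in $E_j|_F$, and at least $2m$ if it occurs in none. Hence $s$
is regular, and its zero set is exactly $F\setminus O$.

Regard $s$ as an invariant function on the total space of $\mathcal M$, quadratic on the fibers.
Let $\omega$ be a non-zero vector over a point of $O$. The level set $\{s=s(\omega)\}$ is closed and
is a double cover of $O$. All orbits in it have the same dimension, so they are closed. The total
space of $\mathcal M$ maps properly and equivariantly to that of $\mathcal O(mK_X)$. Therefore
$G\omega$ is closed there as well.

(2) Let $\omega\ne0$ lie over $x$ and have a closed orbit. This orbit is closed in an affine
variety, namely the total space if $X$ is affine and the cone if $X$ is Fano. By (F1), $G_\omega$
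is reductive. It is the kernel of a character of $G_x$, so $G_x$ is reductive.
\end{proof}

Log terminal singularities cannot be replaced by log canonical ones. Let $\K^*$ act by scaling on
the affine cone over a smooth plane cubic $h(x,y,z)=0$, or on its projective closure. On the affine
cone the canonical bundle is generated by the invariant form
$dx\wedge dy/(\partial h/\partial z)$. Hence general orbits in the total space have limits over
the vertex, although general stabilizers are trivial.

\begin{proof}[Proof of Corollary \ref{finite}]
By Theorem \ref{stability}, general stabilizers are finite if and only if general points are
anticanonically stable. By (F2), a point $x$ is stable if and only if each non-trivial $\tau$ has
negative weight on the fiber of $\mathcal O(K_X)$ at $\lim\tau(t)x$. By Lemmas \ref{generic} and
\ref{schubert}(1), the pairs that arise from general $x$ are, up to conjugation, those of the
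feasible problems. For such a pair the weight is $2\sum_i\angs{\rho(Q_i),\tau}$.
\end{proof}

Theorem \ref{stability} applies equally to configurations of points on other Fano varieties. Here
is one consequence over $\mathbb C$.

\begin{corollary}
Let $(X,\omega)$ be a K\"ahler--Einstein Fano manifold of dimension at least $2$. Suppose that
general $n$-tuples of points have reductive stabilizers in $\mathop{\rm Aut}^\circ X$. Then the
blow-up of $X$ at $n$ general points, with exceptional divisors $E_i$, has an extremal K\"ahler
metric in the class $[\omega]-\varepsilon\sum_i[E_i]$ for all small $\varepsilon>0$.
\end{corollary}

\begin{proof}
By Matsushima's theorem, $\mathop{\rm Aut}^\circ X$ is the complexification of the group of
Hamiltonian isometries. Since $\omega$ is K\"ahler--Einstein, the moment map $\mu$ of the natural
linearization of $-K_X$ has mean zero. By Theorem \ref{stability} for $X^n$ and the Kempf--Ness
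theorem, a general $n$-tuple has a translate $(p_i)$ with $\sum\mu(p_i)=0$. For distinct points
satisfying this equation, the metric exists by \cite[Theorem 1]{Sz}.
\end{proof}

\section{Existence of an open orbit}\label{open}

\subsection{The general statement}
Let $H$ be a connected reductive group with simply connected derived group, let $X$ be a flag
variety of $H$, and let $G$ act through a homomorphism $G\to H$. Let $V_1,\ldots,V_p$ be the
fundamental $H$-modules corresponding to the maximal parabolic subgroups that contain the
stabilizer of a point of $X$. Thus $X\subseteq\prod\mathbf P(V_a)$, and a point $x\in X$ is a tuple
of lines $x_a\subseteq V_a$. Put $V=\bigoplus V_a$ and
$$
\widehat X=\{v\in V:\text{ for some }x\in X,\ v_a\in x_a\text{ for all }a\}.
$$
This is an irreducible closed subvariety of $V$, and $\K[\widehat X]$ is factorial \cite{VP}.

For a pair $(\tau,C)$, let $m_a$ be the weight of $\tau$ on the line $y_a$, where $y\in C$. Call the
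pair \textit{contracting} if it is dominant, $\tau$ lies in $G'$, and all $m_a\ge0$. For such a
pair put $L=G^\tau$ and $J=\{a:m_a=0\}$. Let $Y$ be the image of $C$ in
$\prod_{a\in J}\mathbf P(V_a)$; it is a flag variety of $H^\tau$. Its cone
$$
\widehat Y=\{v\in V:\ v_a=0\text{ for }a\notin J,\text{ and for some }y\in C,\
v_a\in y_a\text{ for }a\in J\}
$$
is an irreducible closed $L$-invariant subvariety of $\widehat X^\tau$. Let $S_1$ be the largest
subtorus of $Z(L)\cap G'$ that acts trivially on $\widehat Y$.

A pair $(\sigma,D)$ for the action of $L$ on $Y$ is \textit{balanced} if it is dominant and
$\sigma$ acts trivially on the fibers of $\mathcal O(K_Y)$ over $D$. For such a pair put
$M=L^\sigma$, and let $S_2$ be the largest subtorus of $Z(M)$ that acts trivially on $D$.

\begin{theorem}\label{general}
Choose a contracting pair $(\tau,C)$ on $X$ with $\dim S_1$ maximal, and then a balanced pair
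$(\sigma,D)$ on $Y$ with $\dim S_2$ maximal. Then $M/S_2$ acts on $D$ with finite general
stabilizers, and
$$
c(G,X)=\dim D-\dim M/S_2.
$$
\end{theorem}

The theorem follows at once from Lemma \ref{maximal} and Propositions \ref{first} and \ref{second}
below. The first choice makes general stabilizers reductive, so that Theorem \ref{stability}
applies. The second makes them finite.

\subsection{Reduction to reductive stabilizers}
Let $(\tau,C)$ be contracting, and put $L_0=L\cap G'=(G')^\tau$. Let $v\in\widehat X$ have non-zero
components and lie over $x\in C^+$. Then $\tau(t)v_a=t^{m_a}(u_a+O(t))$, where $u_a$ spans the
$a$-th line of $\lim\tau(t)x$. Hence
\begin{equation}\label{limit}
w=\lim\tau(t)v\text{ exists},\qquad w\in\widehat Y,\qquad J=\{a:w_a\ne0\}.
\end{equation}

\begin{lemma}\label{maximal}
If $\dim S_1$ is maximal among contracting pairs, then $\widehat Y$ contains a stable point for
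$L_0/S_1$.
\end{lemma}

\begin{proof}
Take $x\in C^+\cap X^{\rm gen}$, and take $v$ and $w$ as in (\ref{limit}). Let $\eta$ be a
one-parameter subgroup of $L_0$ such that $w'=\lim\eta(t)w$ exists. Every one-parameter subgroup of
$L_0/S_1$ has a positive multiple that lifts to $L_0$. So by (F2) it suffices to show that $\eta$
lies in $S_1$.

The subgroups $\tau$ and $\eta$ commute. Put $\tau'(t)=\tau(t^N)\eta(t)$ with $N$ large. Decompose
$V$ and the Lie algebras of $G$ and $H$ into joint weight spaces of $\tau$ and $\eta$. This shows
that
$$
\lim\tau'(t)v=w',\qquad y':=\lim\tau'(t)x=\lim\eta(t)\bigl(\lim\tau(t)x\bigr)\in C,
$$
and that
$$
V^{\tau'}=V^\tau\cap V^\eta,\qquad G^{\tau'}=G^\tau\cap G^\eta,\qquad H^{\tau'}\subseteq H^\tau.
$$

Let $C'=H^{\tau'}y'\subseteq C$. The pair $(\tau',C')$ is dominant because $x\in X^{\rm gen}$, and
it is contracting because $\lim\tau'(t)v$ exists. Mark the objects attached to it with a prime. If
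$w_a'\ne0$, then $w_a\ne0$. So $J'\subseteq J$, and therefore
$\widehat Y'\subseteq\widehat Y\cap V^\eta$.

Both $S_1$ and $\eta(\K^*)$ lie in $Z(G^{\tau'})\cap G'$, and by the last inclusion they act
trivially on $\widehat Y'$. Thus both lie in $S_1'$. Maximality gives $S_1'=S_1$, so $\eta$ lies in
$S_1$.
\end{proof}

\begin{proposition}\label{first}
Let $(\tau,C)$ be a contracting pair such that $\widehat Y$ contains a stable point for $L_0/S_1$.
Then $L_y^\circ$ is a torus for general $y\in Y$, and $c(G,X)=c(L,Y)$.
\end{proposition}

\begin{proof}
By (F3), over a general $y\in Y$ there is a stable point $w\in\widehat Y$. A unipotent element of
$L_y$ lies in $G'$ and acts trivially on the lines $y_a$, $a\in J$, so it lies in $(L_0)_w$. The
identity component of this group is the torus $S_1$, so the element is trivial. Hence $L_y^\circ$
is a torus.

Consider the morphism
$$
\varphi\colon\widehat Y\git L_0\to\widehat X\git G'.
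$$
It is finite by Proposition \ref{luna}, since $\widehat Y$ is closed in $\widehat X^\tau$. It is
also dominant. Indeed, $G'C^+=GC^+$ is dense in $X$, and the points $v$ and $w$ in (\ref{limit})
have the same image in $\widehat X\git G'$.

Let $A=Z(G)^\circ\times(\K^*)^p$, where $(\K^*)^p$ scales the summands $V_a$. The morphism
$\varphi$ is $A$-equivariant. As it is finite and dominant, its source and target have the same
dimension, and it preserves the dimensions of $A$-orbits. So
$$
c(A,\widehat Y\git L_0)=c(A,\widehat X\git G').
$$
By the two cases of (F3), the function fields of these quotients are $\K(\widehat Y)^{L_0}$ and
$\K(\widehat X)^{G'}$. Since $L=L_0Z(G)^\circ$ and $G=G'Z(G)^\circ$, their subfields of
$A$-invariants are $\K(Y)^L$ and $\K(X)^G$. Hence $c(L,Y)=c(G,X)$.
\end{proof}

\subsection{Reduction to finite stabilizers}

\begin{proposition}\label{second}
Let a connected reductive group $L$ act on a flag variety $Y$ with reductive general stabilizers,
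and let $(\sigma,D)$ be a balanced pair. Then $LD$ is dense in $Y$. If $\dim S_2$ is maximal among
balanced pairs, then $M_z^\circ=S_2$ for general $z\in D$, and
$$
c(L,Y)=\dim D-\dim M/S_2.
$$
\end{proposition}

\begin{proof}
The variety $Y$ is smooth and Fano. By Theorem \ref{stability}, there is a dense invariant open set
$Y^\circ\subseteq Y^{\rm gen}$ whose points are anticanonically polystable and have reductive
stabilizers. We may assume that it has a geometric quotient $\pi\colon Y^\circ\to B$.

Let $y\in D^+\cap Y^\circ$, and let $\omega$ be a non-zero vector of $\mathcal O(K_Y)$ over $y$. As
$\sigma$ has weight zero over $D$, the limit of $\sigma(t)\omega$ exists. It lies in the closed
orbit $L\omega$, so $\lim\sigma(t)y\in Ly\cap D$. Thus $LD$ contains the dense set
$LD^+\cap Y^\circ$. In particular, $D^\circ=D\cap Y^\circ$ is non-empty and $\pi|_{D^\circ}$ is
dominant.

Now let $\dim S_2$ be maximal. Take $z\in D^\circ$ and a maximal torus $R$ of $L_z$ containing
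$S_2$. A sufficiently general one-parameter subgroup $\sigma'$ of $R$ has the same centralizer in
$L$ and the same fixed locus in $Y$ as $R$. Let $D'$ be the component of this locus through $z$.
The pair $(\sigma',D')$ is dominant because $z\in Y^{\rm gen}$. It is balanced because $z$ is
polystable: a non-zero weight would put $0$ in the orbit closure of any vector over $z$. The torus
attached to this pair contains $R$, so maximality gives $R=S_2$.

Since $\sigma(\K^*)\subseteq S_2\subseteq Z(M)$, the group $M$ is the centralizer of $S_2$ in $L$.
A maximal torus of the reductive group $L_z^\circ$ is its own centralizer, so $M_z^\circ=S_2$.

If $g\in L$ and $gz\in D$, then $S_2$ and $g^{-1}S_2g$ are maximal tori of $L_z$. They are conjugate
in $L_z$, so $gz\in N_L(S_2)z$. Therefore
$$
Mz\subseteq Lz\cap D\subseteq N_L(S_2)z.
$$
As $M$ has finite index in $N_L(S_2)$, all non-empty fibers of $\pi|_{D^\circ}$ have dimension
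$\dim M/S_2$. Hence $c(L,Y)=\dim B=\dim D-\dim M/S_2$.
\end{proof}

This completes the proof of Theorem \ref{general}. If general stabilizers on $X$ are already
reductive, one may skip the first choice and apply Proposition \ref{second} to $X$ itself. Then
$\dim S_2$ is their rank.

\subsection{Multiple flag varieties}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $G$ is simply connected, and we take $H=G^n$. By Lemma \ref{schubert}(1),
dominant pairs correspond to feasible problems. For the problem $(\tau;Q_1,\ldots,Q_n)$, an index
$a$ amounts to a number $i$ and a maximal parabolic subgroup $Q\supseteq Q_i$. Let $\pi_Q$ be the
fundamental weight of $Q$. Then $m_a=\angs{\pi_Q,\tau}$, and $\rho(Q)$ is a positive multiple of
$\pi_Q$. So the two meanings of ``contracting'' agree, and they give the same variety $Y$.

The group $Z(L)$ acts on the $a$-th component of a vector of $\widehat Y$ through $\pi_Q$. The
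common kernel of the characters $\pi_Q$ of $Q_i'$, for $Q\supseteq Q_i'$, is $[Q_i',Q_i']$. Hence
$S_1=S^\circ$.

For a problem $(\sigma;R_1,\ldots,R_n)$ on $Y$ we have $D=\prod M/(M\cap R_i)$. The weight of
$\sigma$ on $\mathcal O(K_Y)$ over $D$ is $2\sum_i\angs{\rho(R_i),\sigma}$, with $\rho$ computed in
$L$. So the two meanings of ``balanced'' agree. Finally, $S_2=Z(M)^\circ$, and so
$\dim M/S_2=\dim[M,M]$. Now apply Theorem \ref{general}.
\end{proof}

As an illustration, we recover one of the cases in \cite{Dev}. Let $G=SO_{2l}$ with $l\ge4$ even,
and let $X$ consist of three flags $\ell_i\subset\Lambda_i$, where $\ell_i$ is a line and the
$\Lambda_i$ are maximal isotropic subspaces from one family. For a general point we can write
$\K^{2l}=U\otimes\K^2$ with both factors symplectic, so that $\Lambda_i=U\otimes e_i$ and
$\ell_i=\K u_i\otimes e_i$; see \cite[Lemma 1]{Dev}.

The space $\angs{u_1,u_2,u_3}^\perp$ contains an isotropic subspace $F$ of dimension $k=l/2-1$. Let
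$\tau$ be a one-parameter subgroup of $Sp(U)$ with distinct positive weights on $F$ and weight zero
on $F^\perp/F$. It defines a contracting pair with all $m_a=0$, for which
$$
L=(GL_2)^k\times SO_4,\qquad S_1=Z(L)^\circ,\qquad Y=\bigl((\mathbf P^1)^3\bigr)^{k+2}.
$$
The group $L/S_1$ is isogenous to $(SL_2)^{k+2}$. Three distinct points of $\mathbf P^1$ with equal
weights are stable, so by (F2) the cone $\widehat Y$ has stable points. Proposition \ref{first}
gives $c(G,X)=c(L,Y)=0$.

\subsection{Linear representations}
Let $U\ne0$ be a $G$-module. Denote by $\Phi$ the set of roots of $G$ and by $\Psi$ the multiset of
weights of $U$. For one-parameter subgroups $\tau,\sigma$ of $T$, let $\Phi_\tau$ and $\Psi_\tau$
consist of the elements vanishing on $\tau$. Let $\Phi_{\tau,\sigma}$ and $\Psi_{\tau,\sigma}$
consist of those vanishing on both. Call $\tau$ \textit{feasible for} $(\Phi,\Psi)$ if
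$$
\prod_{\chi\in\Psi,\ \angs{\chi,\tau}<0}\chi
$$
lies outside the ideal generated by the homogeneous invariants of positive degree of the Weyl group
of $\Phi$.

\begin{corollary}\label{linear}
Choose $\tau$ in $T\cap G'$, feasible for $(\Phi,\Psi)$, so that the common kernel of
$\Phi_\tau\cup\Psi_\tau$ in $T\cap G'$ has maximal dimension. Then choose $\sigma$ in $T$, feasible
for $(\Phi_\tau,\Psi_\tau)$ and with $\sum_{\chi\in\Psi_\tau}\angs{\chi,\sigma}=0$, so that the rank
$r$ of $\Phi_{\tau,\sigma}\cup\Psi_{\tau,\sigma}$ is minimal. Then
$$
c(G,U)=|\Psi_{\tau,\sigma}|-|\Phi_{\tau,\sigma}|-r.
$$
In particular, $U$ is prehomogeneous if and only if this number is zero.
\end{corollary}

\begin{proof}
Apply Theorem \ref{general} to $H=GL(U\oplus\K)$ and $X=\mathbf P(U\oplus\K)$, which contains $U$
as an invariant open subset. Here $p=1$. If $m_1>0$, then $GC^+\subseteq\mathbf P(U)$. So a
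contracting pair has $m_1=0$, that is, $Y=C=\mathbf P(U^\tau\oplus\K)$ and $C^+\cap U=U_{\ge0}$. By
Lemma \ref{schubert}(2), such a pair is dominant exactly when $\tau$ is feasible. The torus $S_1$
is the identity component of the stated common kernel.

For a balanced pair, $LD$ is dense by Proposition \ref{second}. So $D$ meets $U$, and
$D=\mathbf P((U^\tau)^\sigma\oplus\K)$. The weight of $\sigma$ on $\mathcal O(K_Y)$ at the origin
of $U$ is $-\sum_{\chi\in\Psi_\tau}\angs{\chi,\sigma}$. Dominance is again decided by Lemma
\ref{schubert}(2), applied to the $L$-module $U^\tau$. Finally, $\dim D=|\Psi_{\tau,\sigma}|$,
$\dim S_2=\dim T-r$, and $\dim M/S_2=|\Phi_{\tau,\sigma}|+r$.
\end{proof}

\end{document}
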